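\documentclass{amsart}
\usepackage{amssymb,amsmath,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\D}{\mathcal D}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ba}{\mathbf a}
\newcommand{\HH}{\mathbb H^n}

\begin{document}
\title[Sharp Weyl law for the Hodge Laplacian]
{Sharp Weyl law for the Hodge Laplacian under a lower curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Weyl's law with the optimal remainder for the Hodge Laplacian in
every degree. The constant depends only on the dimension, lower bounds for
the sectional curvature and the volume, and an upper bound for the
diameter. The result is deduced from a pointwise asymptotic formula for the
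eigenforms, in which the only curvature assumption is a lower Ricci bound.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$, $n\ge2$, be a closed, connected, oriented Riemannian
manifold, and let $\Delta=-d\delta-\delta d$ be its Hodge Laplacian on
$p$-forms. Write $0\le\lambda_1\le\lambda_2\le\cdots$ for the eigenvalues
of $-\Delta$ and $\phi_1,\phi_2,\dots$ for orthonormal eigenforms. Put
\[
\rho_\lambda(y)=\sum_{\lambda_j\le\lambda}|\phi_j|^2(y),\qquad
N_p(\lambda)=\int_M\rho_\lambda,\qquad
c_{n,p}=\binom np\frac{\omega_n}{(2\pi)^n},
\]
where $\omega_n$ is the volume of the unit ball of $\mathbb R^n$. Thus
$N_p$ counts the eigenvalues. Our main result is the following.

\begin{theorem}\label{thA}
Suppose that $M$ has sectional curvature at least $-K$, diameter at most
$D$ and volume at least $v$. Then for all $0\le p\le n$ and $\lambda\ge1$,
\begin{equation}\label{weyl}
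\big|N_p(\lambda)-c_{n,p}\vol(M)\,\lambda^{\frac n2}\big|
\le\int_M\big|\rho_\lambda-c_{n,p}\,\lambda^{\frac n2}\big|
\le C\,\lambda^{\frac{n-1}2},
\end{equation}
where $C=C(n,K,D,v)$.
\end{theorem}

The exponent is optimal, since $N_p$ has jumps of this order on the round
sphere. No upper curvature bound and no injectivity radius bound are
assumed, so a wave parametrix is not available on any uniform time
interval. For $2\le p\le n-2$ the hypotheses do not even bound the
curvature term of the Bochner--Weitzenb\"ock formula from below.

Theorem \ref{thA} comes from a pointwise formula that holds on a larger
class. Let $\mathcal M(n,K,D,v)$ consist of the manifolds with
$\mathrm{Ric}\ge-(n-1)K$, diameter at most $D$ and volume at least $v$.

\begin{theorem}\label{thB}
Let $M\in\mathcal M(n,K,D,v)$ and $1\le q<2$. There is a measurable
function $T:M\to(0,1]$ with $\int_MT^{-q}\le C$ such that for all $p$, all
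$y\in M$ and all $\lambda\ge T(y)^{-2}$,
\begin{equation}\label{point}
\big|\rho_\lambda(y)-c_{n,p}\,\lambda^{\frac n2}\big|
\le\frac{C}{T(y)}\,\lambda^{\frac{n-1}2}.
\end{equation}
Here $C=C(n,K,D,v,q)$.
\end{theorem}

The estimate \eqref{weyl} itself is false on $\mathcal M(n,K,D,v)$ for
$2\le p\le n-2$. Indeed, Perelman's four-manifolds \cite{P} and their
products with tori have unbounded Betti number $b_p$. The next result shows
that control of the local topology is all that has to be added.

\begin{theorem}\label{thC}
Let $M\in\mathcal M(n,K,D,v)$ and $\lambda\ge1$. With $C=C(n,K,D,v)$:

\noindent(1) $N_p(\lambda)\ge c_{n,p}\vol(M)\lambda^{\frac n2}
-C\lambda^{\frac{n-1}2}$ for every $p$.

\noindent(2) The estimate \eqref{weyl} holds for $p=0,1,n-1,n$.

\noindent(3) If $n=4$, then
$|N_2(\lambda)-b_2-c_{4,2}\vol(M)\lambda^2|\le C\lambda^{\frac32}$.

\noindent(4) If every ball $B_r(x)$ with $r\le1/L$ is contractible in
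$B_{Lr}(x)$, then \eqref{weyl} holds for every $p$, with $C$ depending also
on $L$.
\end{theorem}

We record two consequences.

\begin{corollary}\label{cor}
(1) Under the hypotheses of theorem \ref{thA}, for every $k\ge1$ the
multiplicity of $\lambda_k$ is at most $Ck^{1-\frac1n}$, and
\[
\Big|\lambda_k-\Big(\frac{k}{c_{n,p}\vol(M)}\Big)^{\frac2n}\Big|
\le C\,k^{\frac1n}.
\]
(2) Under the hypotheses of theorem \ref{thB}, let $\omega$ be a linear
combination of eigenforms with
$\sqrt\lambda\le\sqrt{\lambda_j}\le\sqrt\lambda+1$, and let
$\|\omega\|_{2}\le1$. If $\lambda\ge T(y)^{-2}$, then
\[
\big(|d\omega|^2+|\delta\omega|^2+\lambda|\omega|^2\big)(y)
\le C\,T(y)^{-1}\lambda^{\frac{n+1}2}.
\]
\end{corollary}

Uniform estimates for the spectrum on forms go back to Li \cite{L}, who
assumed a lower bound for the curvature operator. Our starting point is the
paper of Wang and Zhou \cite{WZ}. Under $|Rm|\le K$ they bound
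$|\nabla\omega|^2+\lambda|\omega|^2$ by $C\lambda^{\frac n2+1}$ for
normalized combinations of eigenforms with eigenvalues at most $\lambda$,
and they deduce $\lambda_k\ge ck^{2/n}$ for $k>b_p$. Under the hypotheses
of theorem \ref{thA}, upper bounds for the eigenvalues are due to Lott
\cite{Lo}. The matching lower bounds, conjectured by him, were obtained
very recently by Lebedeva \cite{Le} from bi-Lipschitz stability; see also
Galaz-Garc\'{\i}a and Tadman \cite{GT}, and \cite{H,X1} for one-forms under
a lower Ricci bound. These results give spectral convergence, and they
determine $\lambda_k$ up to a bounded factor. Corollary \ref{cor}
determines $\sqrt{\lambda_k}$ up to a bounded additive error. We do not use
any of these recent results.

For a fixed smooth metric, the sharp remainder is a classical result of
Levitan, Avakumovi\'c and H\"ormander; see \cite{Ho}. Donnelly \cite{Do}
proved the corresponding sup norm bound for eigenfunctions with constants
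controlled by two-sided curvature bounds and the injectivity radius. On
singular spaces with a lower Ricci bound, the leading term for functions
was found in \cite{AHT,ZZ}. Integrating a pointwise remainder that blows up
near the singularities is an idea of Seeley \cite{S}. Other borrowed ideas
are credited where they are used.

Sections 2 and 3 concern only functions. In section 2 we construct $T$. In
section 3 we construct a phase and an amplitude, which take the place of
the Hadamard parametrix beyond the cut locus. Forms enter in section 4,
where theorem \ref{thB} is proved. Section 5 contains the topological
argument and the remaining proofs.

\section{Harmonic functions and volume of small balls}

After scaling we may assume $\mathrm{Ric}\ge-(n-1)$. The constants $c,C$,
and those implied by $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on
$n,K,D,v$ and on fixed exponents. We use freely volume comparison, which
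gives $\vol B_r(x)\asymp r^n$ for $r\le1$, Buser's Poincar\'e inequality,
and the Li--Yau estimates \cite{LY} for the scalar heat kernel $H_t$. In
particular, for $\tau\le1$,
\begin{equation}\label{gauss}
H_{\tau^2}(x,z)+\tau|\nabla H_{\tau^2}|(x,z)\lesssim
q_\tau(x,z):=\tau^{-n}e^{-c\,d(x,z)^2/\tau^2}.
\end{equation}
A \emph{cutoff for} $B_s(x)$ is a function $0\le\chi\le1$, compactly
supported in $B_s(x)$ and equal to $1$ on $B_{s/2}(x)$, with
$s|\nabla\chi|+s^2|\Delta\chi|\lesssim1$. Such functions exist by
\cite{CC1}.

Let $V_{-1}(r)$ be the volume of an $r$-ball in hyperbolic space $\HH$. The
deficit
\[
\nu(x,r)=1-\vol B_r(x)/V_{-1}(r)
\]
is nonnegative and nondecreasing in $r$. For a map $u=(u_1,\dots,u_n)$ let
$G=(\langle\nabla u_i,\nabla u_j\rangle)$. We call $u$ an
\emph{$\varepsilon$-splitting} of a ball $B_r$ if it is harmonic,
$|\nabla u|\le C(n)$, and
$\fint_{B_r}(|G-\Id|^2+r^2|\nabla^2u|^2)\le\varepsilon^2$. For
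$\varepsilon_*>0$ put
\[
R(x)=\sup\{r\le\varepsilon_*:\ \nu(x',r)\le\varepsilon_*
\text{ for all }x'\in B_r(x)\}.
\]
This function is positive and $1$-Lipschitz. We need two results from the
structure theory of lower Ricci bounds.

\medskip\noindent
\textbf{(A)} \emph{Given $\varepsilon>0$, the following holds if
$\varepsilon_*=\varepsilon_*(n,\varepsilon)$ is small. For $s\le R(x)/10$
there is an $\varepsilon$-splitting $u$ of $B_{4s}(x)$ such that, for each
$y\in B_s(x)$ and $r\le s$, the map $Au$ is an $\varepsilon$-splitting of
$B_r(y)$ for some matrix $A$ with $|A|\le C(n)(s/r)^\varepsilon$.}

\smallskip\noindent
\textbf{(B)} \emph{For $\varepsilon_*>0$ and $0<a<2$ one has
$\int_MR^{-a}\le C(n,D,v,\varepsilon_*,a)$.}

\medskip
Statement (A) combines almost volume rigidity and the existence of splitting
maps \cite{CC1,CC2} with the transformation theorem of Cheeger, Jiang and
Naber \cite[section 7]{CJN}; see also \cite[Proposition 3.13 and Corollary
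3.16]{BNS}. Statement (B) is the volume estimate of Cheeger and Naber
\cite{CN} for tubes around the quantitative $(n-2)$-stratum, combined with
volume convergence and the absence of codimension one singularities
\cite{CC2}.

\begin{lemma}\label{leT}
Let $1<a<2$. There is a measurable $T:M\to(0,1]$ with
$\int_MT^{-a}\lesssim1$ and the following property. For every $y$, with
$T=T(y)$, there is a harmonic map $u:B_T(y)\to\mathbb R^n$ such that
$u(y)=0$, $G(y)=\Id$, $|\nabla u|\lesssim1$, and for all $r\le T$,
\begin{gather}
\fint_{B_r(y)}\big(|G-\Id|^2+r^2|\nabla^2u|^2+r^2|\Delta\tr G|\big)
\lesssim(r/T)^a,\label{reg1}\\
\nu(y,r)\lesssim(r/T)^a.\label{reg2}
\end{gather}
\end{lemma}

The property clearly persists if $T$ is decreased.

\begin{proof}
We first arrange \eqref{reg1}. Fix $\varepsilon$ small with
$a'=a+2\varepsilon<2$, and take $R$ as in (A). Cover $M$ by balls
$B_{s_i}(x_i)$, $s_i=R(x_i)/10$, with the balls $B_{s_i/5}(x_i)$ disjoint.
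By (B), $\sum s_i^{n-a'}\lesssim1$. Let $B_s(x)$ be one of these balls and
let $u$ be given by (A). The Bochner formula gives
\[
\mathfrak m(u):=\Delta\tr G+2(n-1)\tr G\ge2|\nabla^2u|^2,
\]
and integration against a cutoff gives
$\int_{B_{2s}(x)}\mathfrak m(u)\lesssim s^{n-2}$. Since $\mathfrak m(u)$ is
the trace of a nonnegative quadratic form on the span of the $u_i$, we have
$\mathfrak m(Au)\le|A|^2\mathfrak m(u)$. For $y\in B_s(x)$ define $T_1(y)$
by
\[
T_1(y)^{-a}=C_0\Big(s^{-a'}+\sum_{r=2^{-k}s,\ k\ge0}
r^{2-a'}\fint_{B_r(y)}\mathfrak m(u)\Big),
\]
where $C_0$ is a large constant. Then $T_1\le s$, and
$\int_{B_s(x)}T_1^{-a}\lesssim C_0s^{n-a'}$ by Fubini's theorem. Assigning
each $y$ to one ball of the cover, we get $\int_MT_1^{-a}\lesssim C_0$.

Replace $u$ by $Au$, where $A$ corresponds to $B_{T_1}(y)$. For $r\le T_1$,
\[
r^2\fint_{B_r(y)}\mathfrak m(u)\lesssim
C_0^{-1}T_1^{-2\varepsilon-a}r^{a'}\le C_0^{-1}(r/T_1)^a .
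\]
Summing the Poincar\'e inequality over dyadic radii gives
$|G(y)-\Id|\le\varepsilon+CC_0^{-1/2}\le\frac12$ and
$\fint_{B_r(y)}|G-G(y)|^2\lesssim(r/T_1)^a$. Hence $G(y)^{-1/2}(u-u(y))$
satisfies \eqref{reg1} with $T=T_1$.

Next we show that
\begin{equation}\label{deficit}
\int_M\nu(y,r)\,dy\lesssim r^a\qquad(r\le1).
\end{equation}
Let $u$ be the map just constructed, $\chi$ a cutoff for $B_{T_1}(y)$, and
$P_t$ the heat semigroup. Let $t\le T_1^2$ and
$\vartheta=(\sqrt t/T_1)^a$. Apply $P_tf=f+\int_0^tP_s\Delta f\,ds$ in turn
to $f=\chi\tr G$, $\chi|u|^2$ and $\chi u_i$. By \eqref{gauss}, the terms
containing derivatives of $\chi$ cause relative errors $O(e^{-cT_1^2/t})$
at $y$. Using \eqref{reg1} and $\Delta|u|^2=2\tr G$, we obtain at $y$
\[
P_t(\chi\tr G)\le n+C\vartheta,\quad
P_t(\chi|u|^2)\le2nt(1+C\vartheta),\quad
|\nabla P_t(\chi u_i)-\nabla u_i|\lesssim\vartheta .
\]
Put $\mathcal I(y,t)=\int|\nabla_yH_t(y,z)|^2H_t(y,z)^{-1}dz$. As in the
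Cram\'er--Rao inequality,
\[
n-C\vartheta\le\sum_i\langle\nabla u_i,\nabla P_t(\chi u_i)\rangle(y)
\le\int\chi|u|\,|\nabla_yH_t|\,dz
\le\big(\mathcal I\cdot P_t(\chi|u|^2)\big)^{\frac12}.
\]
So $\mathcal I(y,t)\ge\frac n{2t}(1-C\vartheta)$, and this is trivially
true also for $t>T_1^2$.

Now let $\mathcal S(y,t)=\frac n2\log(4\pi et)+\int H_t\log H_t\,dz$. It
tends to $0$ uniformly as $t\to0$. By the symmetry of $H_t$,
\[
\frac d{dt}\int_M\mathcal S\,dy=\int_M\Big(\frac n{2t}-\mathcal I\Big)dy
\lesssim t^{\frac a2-1}.
\]
Put $\Gamma(y,t)=(4\pi t)^{-n/2}\int e^{-d(y,z)^2/4t}dz$. Laplacian
comparison gives $\int d^2H_t\le2nt+Ct^2$ for $t\le1$, so
$1-\Gamma\le-\log\Gamma\le\mathcal S+Ct$ by Jensen's inequality. The
corresponding integral $\Gamma_{-1}$ on $\HH$ is at most $1+Ct$, and
\[
\Gamma_{-1}-\Gamma=(4\pi t)^{-\frac n2}\int_0^\infty\frac s{2t}\,
e^{-s^2/4t}\,V_{-1}(s)\,\nu(y,s)\,ds\gtrsim\nu(y,\sqrt t).
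\]
Thus $\nu(y,\sqrt t)\lesssim\mathcal S+Ct$, which proves \eqref{deficit}.

As $a$ was arbitrary, \eqref{deficit} also holds with $a'$ in place of $a$.
Summing over dyadic radii, we see that $\sup_{r\le1}r^{-a}\nu(y,r)$ has
bounded integral. Define $T$ by
$T^{-a}=T_1^{-a}+\sup_{r\le1}r^{-a}\nu(\cdot,r)$.
\end{proof}

With $a=1$, the estimate \eqref{deficit} is due to Bru\`e, Mondino and
Semola \cite{BMS}. Related bounds for the volume deficit appear in recent
work on the integral of scalar curvature \cite{X2}, and we claim no
priority for it.

\section{Analysis of the Green's function}

In this section $M$ is closed, $\mathrm{Ric}\ge-(n-1)$, and
$\vol B_r(x)\gtrsim r^n$ for all $x$ and $r\le1$. The diameter plays no
role. We fix a point $y$ with $\nu(y,r)\lesssim r^a$ for all $r>0$, and
write $d_y=d(y,\cdot)$. Let $\mu$ be large and $h=1/\mu$.

Let $\mathcal G$ be the Green's function of $\mu^2-\Delta$ with pole $y$,
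and let $Y(s)$ be the same function on $\HH$. By the comparison theorem of
Cheeger and Yau \cite{CY}, $\mathcal G\ge Y(d_y)$. Following Colding
\cite{C}, who treats $\mu=0$ and $\mathrm{Ric}\ge0$, we define $b$ and $w$
by
\[
\mathcal G=Y(b),\qquad w=1-|\nabla b|^2 .
\]
Then $b\le d_y$, and $b$ is smooth and positive away from $y$. Put
\[
S=\sinh^{n-1},\quad\alpha=\coth,\quad m=(n-1)\alpha,\quad
\kappa=\mu^2Y/|Y'|,\quad\beta=\kappa+(n-2)\alpha .
\]
On $M$ these functions are evaluated at $b$. From $Y''+mY'=\mu^2Y$ we get
$\Delta b=m-(m+\kappa)w$. Hence, for any function $\Psi$ of one variable,
\begin{equation}\label{radial}
\Delta\Psi(b)=(\Psi''+m\Psi')(1-w)-\kappa\Psi'w .
\end{equation}

We have $\kappa'=\kappa^2+m\kappa-\mu^2$ and
$\kappa''=(2\kappa+m)\kappa'+m'\kappa$. If $\kappa'$ were negative
somewhere, $\kappa$ would be concave from there on and would become
negative. If $\kappa$ exceeded $\mu$, it would blow up. Therefore
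\begin{equation}\label{kappa}
0\le\kappa'\le m\kappa,\qquad\kappa\le\mu,\qquad
\kappa\asymp\mu\ \text{ on }[h/10,\infty).
\end{equation}
Also $|Y'|S=(n\omega_n)^{-1}\exp(-\int_0^s\kappa)$. It follows that
$Y(h)\asymp\mu^{n-2}$ and $|Y'|\ge\mu Y\gtrsim\mu^{n-1}e^{-C\mu s}$.

\begin{lemma}\label{leb}
(1) $0\le w\le1$ and $d_y\lesssim b+h$.

\noindent(2) $\int_{\{b\le r\}}\mu r\,w\lesssim r^{n+a}$ for
$h\le r\le\frac1{2n}$.

\noindent(3) If $|\psi'|\le|Y'|$ and $\psi(\infty)=0$, then
\[
\int_M|\psi(b)-\psi(d_y)|+\Big|\int_M\psi(d_y)-\int_{\HH}\psi\Big|
\lesssim h^{2+a}.
\]
\end{lemma}

\begin{proof}
(1) Let $A=\nabla^2b-\alpha(g-db\otimes db)$. Then
$\tr A=-(\kappa+n\alpha)w$ and
\[
|\nabla^2b|^2=|A|^2+(n-1)\alpha^2-2\alpha(m+\kappa)w
+\alpha\langle\nabla b,\nabla w\rangle-\alpha^2w^2 .
\]
Insert this in the Bochner formula for $b$, use
$m'=(n-1)(1-\alpha^2)$, and drop the nonnegative term $(n-1+\kappa')w^2$.
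The result is
\begin{equation}\label{bochner}
-\tfrac12\Delta w+\beta\langle\nabla b,\nabla w\rangle
\ge|A|^2-n\alpha^2w^2-(2\alpha\kappa+n-1+\kappa')\,w .
\end{equation}
Since $|A|^2\ge(\tr A)^2/n\ge n\alpha^2w^2$, the function $w$ has no
negative local minimum on $M\setminus\{y\}$. Near $y$ we have
$|\nabla b|\le|\nabla\mathcal G|/|Y'(d_y)|\to1$. Hence $w\ge0$. The
Gaussian bound for $H_t$ gives
$\mathcal G\lesssim\mu^{n-2}e^{-c\mu d_y}$ where $d_y\ge h$. Together with
the lower bound for $Y$, this yields $d_y\lesssim b+h$.

(2) We may assume that $\mu r$ is large. Let $\psi(s)=e^{-s/r}$ and
$\Psi'=S^{-1}\int_s^\infty\psi S$, so that $\Psi''+m\Psi'=-\psi$. The flux
of $\nabla\Psi(b)=(\Psi'/Y')\nabla\mathcal G$ through small spheres about
$y$ tends to $\int_{\HH}\psi$. Integrating \eqref{radial}, we find
\[
\int_M(\kappa\Psi'-\psi)w=\int_{\HH}\psi-\int_M\psi(b)
\le\int_0^\infty|\psi'|\,V_{-1}\,\nu(y,s)\,ds\lesssim r^{n+a}.
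\]
For $s\ge h$ we have $\kappa\Psi'\gtrsim\mu r\psi$, because
$\Psi'\ge r\psi$. For $s\le h$ we have $\kappa\gtrsim\mu^nS$ and
$S\Psi'\gtrsim r^n$, so the same bound holds. This proves (2).

(3) Since $\int_M\mathcal G=\mu^{-2}=\int_{\HH}Y$, each of the two terms is
at most
\[
\int_M\big(Y(b)-Y(d_y)\big)=\int_0^\infty|Y'|\,V_{-1}\,\nu(y,s)\,ds
\lesssim\int_0^\infty s^{1+a}e^{-c\mu s}ds .\qedhere
\]
\end{proof}

By \eqref{radial}, a Euclidean spherical wave of frequency $\mu$, composed
with $b$, solves the Helmholtz equation up to a relative error $\mu rw$ at
distance $r$. Part (2) bounds this error in $L^1$. We shall need it in
$L^2$, where it can be large because $w$ concentrates near the cut locus.
The amplitude in the next lemma removes the rays that run into this region.
Its equation is suggested by entropic interpolation; compare \cite{GiT}.

Put $r_0=1/(100n)$, $A_h=\{b\le h\}$, and $A_r=\{r/2<b\le r\}$ for
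$r=2^kh$, $k\ge1$.

\begin{lemma}\label{leV}
There is a smooth function $V:M\to[0,1]$ with $V=1$ on $A_h$ and
$|\nabla V|\lesssim\mu$ such that, for all $r=2^kh\le r_0$ with $k\ge0$,
\[
\int_{A_r}\Big((1-V)+(\mu rwV)^2+r^2\langle\nabla b,\nabla V\rangle^2
+(hr\Delta V)^2\Big)\lesssim r^{n+a}.
\]
\end{lemma}

\begin{proof}
We first work at one scale $r\in[2h,2r_0]$. Let $\Omega=\{s_1<b<s_2\}$,
where $s_1\in(r/20,r/10)$ and $s_2\in(10r,20r)$ are regular values of $b$.
Let $V=V_r$ solve
\begin{equation}\label{Veq}
\Delta V+2\beta\langle\nabla b,\nabla V\rangle=2\beta(m+\kappa)wV
\ \text{ in }\Omega,\qquad V=1\ \text{ on }\partial\Omega .
\end{equation}
Since $w\ge0$, the solution exists and $0<V\le1$. Put $\epsilon^2=r^a$.
Rescale all quantities so that $r=1$, keeping their names. On $\Omega$ we
then have $\alpha\asymp1$, $\beta\asymp\kappa\asymp\mu\ge1$,
$|\beta'|\lesssim\mu$, $\beta'+m\beta\ge m\kappa$, and
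$\int_\Omega\mu w\lesssim\epsilon^2$. In particular,
\[
\dv(\beta\nabla b)\ge c\mu-C\mu^2w .
\]
Integrate \eqref{Veq} over $\Omega$ against $1$ and against $1-V$. The
outer normal derivative of $V$ is nonnegative, so we get
\begin{equation}\label{V1}
\int_\Omega(1-V)+h\int_\Omega|\nabla V|^2\lesssim\epsilon^2 .
\end{equation}

Recall the interior estimate
$|\nabla f|(x)\lesssim s^{-1}\sup_{B_s(x)}|f|+s\sup_{B_s(x)}|\Delta f|$,
valid under a lower Ricci bound. Let
$s_x=\min\{h,d(x,\partial\Omega)\}$. Apply the estimate to $V$ at a maximum
point of $s_x|\nabla V|(x)$, with $s$ a small fixed multiple of $s_x$. As
$|\Delta V|\lesssim\mu|\nabla V|+\mu^2$, we find
$s_x|\nabla V|\lesssim1$. Thus $|\nabla V|\lesssim\mu$ on
$\{\frac18\le b\le8\}$.

Let $\chi_1=\chi_1(b)\ge0$ be supported in this set and equal to $1$ on
$\{\frac14\le b\le4\}$. The right side of \eqref{bochner} is at least
$|A|^2-C\mu w$. Multiply \eqref{bochner} by $\chi_1V$ and integrate by
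parts. The coefficient of $w$ on the left becomes
\begin{multline*}
-\tfrac12\Delta(\chi_1V)-\dv(\beta\chi_1V\nabla b)\\
=-\langle\nabla\chi_1,\nabla V\rangle-\tfrac12V\Delta\chi_1
-V(\beta\chi_1)'(1-w)-m\beta\chi_1V ,
\end{multline*}
where the terms of order $\mu^2$ have cancelled by \eqref{Veq}. This
coefficient is $O(\mu)$. Since $\mu w\lesssim|\tr A|$, we conclude that
\begin{equation}\label{V2}
\int\chi_1V\big(|A|^2+\mu^2w^2\big)\lesssim\epsilon^2 .
\end{equation}

Next let $\chi_2=\chi_2(b)$ be supported in $\{\frac14\le b\le4\}$ and
equal to $1$ on $\{\frac12\le b\le2\}$. Put
$J=h^2\int\chi_2^2(\Delta V)^2$. We have
\[
\int\chi_2^2\frac{|\nabla V|^4}{V^2}
=\int\frac1V\dv\big(\chi_2^2|\nabla V|^2\nabla V\big).
\]
By the Cauchy--Schwarz inequality, the integrated Bochner formula and
\eqref{V1},
\begin{equation}\label{V3}
h^2\int\chi_2^2\frac{|\nabla V|^4}{V^2}
\lesssim h^2\int\chi_2^2|\nabla^2V|^2+h^2\int_\Omega|\nabla V|^2
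\lesssim J+\epsilon^2 .
\end{equation}
The field $X=h\beta\nabla b$ satisfies $|X|\lesssim1$ and
$|\nabla X|\lesssim1+|A|$, and \eqref{Veq} reads
$h\Delta V+2\langle X,\nabla V\rangle=O(\mu wV)$. Multiply by
$h\chi_2^2\Delta V$ and use Rellich's identity
\[
-\int\chi_2^2\langle X,\nabla V\rangle\Delta V
=\int\Big(\langle\nabla_{\nabla V}(\chi_2^2X),\nabla V\rangle
-\tfrac12\dv(\chi_2^2X)|\nabla V|^2\Big).
\]
With \eqref{V1}, \eqref{V2} and \eqref{V3} this gives
\[
J\lesssim\epsilon J^{\frac12}+\epsilon^2+h\int\chi_2^2|A||\nabla V|^2
\lesssim\epsilon J^{\frac12}+\epsilon^2 .
\]
Hence $J\lesssim\epsilon^2$. By the equation, also
$\int\chi_2^2\langle\nabla b,\nabla V\rangle^2\lesssim\epsilon^2$.

Finally return to the original scale. Take a dyadic partition of unity
$\zeta_r$, $r=2^kh$, with $\zeta_r$ supported in $[r/2,2r]$, and set
\[
V=1-\sum_{2h\le r\le2r_0}\zeta_r(b)(1-V_r).
\]
Then $V=\sum\zeta_r(b)V_r$ on $\{2h\le b\le r_0\}$. On $\{b\le2h\}$ the
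bound for $\mu rwV$ follows from $w^2\le w$ and lemma \ref{leb}. Since
$|\Delta\zeta_r(b)|\lesssim\mu/r$, the terms containing derivatives of
$\zeta_r$ are controlled by \eqref{V1}.
\end{proof}

\section{Pointwise estimate for eigenforms}

Let $\D=d+\delta$, so that $\D^2=-\Delta$. Write
$X\cdot e=X^\flat\wedge e-\iota_Xe$. For a function $f$ and a form $e$,
\begin{equation}\label{product}
\Delta(fe)=(\Delta f)e+2\nabla_{\nabla f}e+\nabla f\cdot\D e-\D(f\D e).
\end{equation}
No curvature appears in this identity. For a harmonic map $u$ with
$|\nabla u|\lesssim1$, and $I=(i_1<\dots<i_p)$, put
\[
e_I=\Big(1-\frac p{2n}\tr(G-\Id)\Big)\,du_{i_1}\wedge\dots\wedge du_{i_p},
\qquad|e|^2=\sum_I|e_I|^2 .
\]
Then $|e_I|\lesssim1$ and $|\nabla e_I|\lesssim|\nabla^2u|$. Define a
vector field $Z$ by
\[
\langle Z,X\rangle=\sum_I\big(\langle\D e_I,X\cdot e_I\rangle
-\langle\nabla_Xe_I,e_I\rangle\big).
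\]
The next lemma replaces a bound on the Weitzenb\"ock term.

\begin{lemma}\label{leZ}
For some real number $c_0=c_0(n,p)$,
\[
|e|^2=\binom np+O(|G-\Id|^2),\qquad
Z=c_0\nabla\tr G+O(|G-\Id|\,|\nabla^2u|).
\]
\end{lemma}

\begin{proof}
The sum $\sum_I|du_{i_1}\wedge\dots\wedge du_{i_p}|^2$ is the $p$-th
elementary symmetric function of $G$. It equals
$\binom np(1+\frac pn\tr(G-\Id))+O(|G-\Id|^2)$, which gives the first
claim.

At each point $Z$ is a universal polynomial in $du$ and $\nabla^2u$, linear
in $\nabla^2u$. It is unchanged if $u$ is composed with an orthogonal
matrix. The same is true of $\nabla\tr G$. Up to the stated error, we may
replace $du$ by a nearest linear isometry, and use this isometry to
identify the tangent space with $\mathbb R^n$. Then $Z$ is an
$O(n)$-equivariant linear function of the tensor
$u_{i,jk}=\nabla_j\nabla_ku_i$. It is therefore a combination of the traces
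$\sum_ju_{i,jj}=\Delta u_i=0$ and $\sum_ju_{j,ji}=\frac12\nabla_i\tr G$.
\end{proof}

Fix $\lambda=\mu^2\ge1$ and $h=1/\mu$. Let
$\Phi=(\phi_j)_{\lambda_j\le\lambda}$, so that $|\Phi|^2=\rho_\lambda$, and
write $[\Phi]_{x,r}=(\fint_{B_r(x)}|\Phi|^2)^{1/2}$. For any Lipschitz
function $\chi$,
\begin{equation}\label{cacc}
\|\D(\chi\phi_j)\|_2^2=\int(\lambda_j\chi^2+|\nabla\chi|^2)|\phi_j|^2 .
\end{equation}
In particular $[\D\Phi]_{x,r}\lesssim(\mu+r^{-1})[\Phi]_{x,2r}$.

We shall use the following mean value inequality. Let $u$ be defined on
$B_s(x_0)$, with $s\le1$, and let $\chi$ be a cutoff for this ball. For
$x\in B_{s/4}(x_0)$ and $\tau\le\min\{h,s\}$ consider the vector
\[
\ba(x,\tau)=\Big(e^{\lambda_j\tau^2}\int\langle\phi_j,\,
\chi H_{\tau^2}(x,\cdot)\,e_I\rangle\Big)_{\lambda_j\le\lambda,\ I}.
\]
Its limit at $\tau=0$ is $\ba(x,0)=(\langle\phi_j,e_I\rangle(x))$.
Differentiate in $\tau$, and apply \eqref{product} with
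$f=\chi H_{\tau^2}$. By \eqref{gauss},
\begin{gather}
|\tau\partial_\tau\ba(x,\tau)|\lesssim
J_\tau(x)+e^{-cs^2/\tau^2}[\Phi]_{x_0,s},\label{mv}\\
J_\tau(x):=\int_{B_s(x_0)}q_\tau(x,\cdot)\,\tau|\nabla^2u|\,
\big(|\Phi|+\tau|\D\Phi|\big).\notag
\end{gather}
If $[\Phi]_{x,r}\le\Xi$ for all $\tau\le r\le4s$, then \eqref{cacc} and the
Cauchy--Schwarz inequality give
\begin{equation}\label{mv2}
|\ba(x,\tau)|\lesssim\Xi,\qquad
J_\tau(x)\lesssim\Xi\,\Big(\int_{B_s(x_0)}q_\tau(x,\cdot)\,
\tau^2|\nabla^2u|^2\Big)^{\frac12}.
\end{equation}

\begin{lemma}\label{leM}
There are constants $\theta,\varepsilon_*>0$ such that, with
$\ell(x)=\min\{h,\theta^2R(x)\}$,
\[
[\Phi]_{x,r}\lesssim\ell(x)^{-\frac n2}\big(\ell(x)/r\big)^{\frac14}
\qquad\text{for all }x\in M,\ r\le\ell(x).
\]
\end{lemma}

\begin{proof}
We shall choose $\theta\le1/20$, then $\varepsilon$, and then
$\varepsilon_*$ by (A). Implied constants in this proof do not depend on
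these choices. Let $\mathfrak M$ be the best constant in the asserted
inequality. It is finite because $\Phi$ is bounded. Fix $x_0$ and
$r\le\ell=\ell(x_0)$, and put
\[
\Xi(\sigma)=\ell^{-\frac n2}(\ell/\sigma)^{\frac14},\qquad
\tau=\min\{r/\theta,\ell\},\qquad s=\tau/\theta\le\theta R(x_0).
\]
On $B_{10s}(x_0)$ we have $\ell(x)\asymp\ell$. Covering larger balls by
smaller ones, we see that
$[\Phi]_{x,\sigma'}\lesssim\mathfrak M\,\Xi(\sigma)$ whenever
$x\in B_{3s}(x_0)$, $\sigma\le\ell$ and $\sigma\le\sigma'\le4s$. Let $u$ be
an $\varepsilon$-splitting of $B_{4s}(x_0)$. Where $|G-\Id|$ is small, the
$e_I$ are almost orthonormal. So everywhere on $B_r(x_0)$,
\begin{equation}\label{three}
|\Phi|\lesssim|\ba(\cdot,\tau)|
+\int_0^\tau|\partial_\sigma\ba(\cdot,\sigma)|\,d\sigma
+|G-\Id|^{\frac12}|\Phi| .
\end{equation}
We estimate the quadratic mean of each term over $B_r(x_0)$.

If $\tau=r/\theta$, the first term is
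$O(\theta^{1/4}\mathfrak M\,\Xi(r))$ by \eqref{mv2}. If $\tau=\ell$,
Bessel's inequality bounds it by
$C\|H_{\ell^2}(x,\cdot)\|_2\lesssim\Xi(r)$.

For the second term we use \eqref{mv}. The exponential term contributes
$O(e^{-c/\theta^2}\mathfrak M\,\Xi(r))$. The Bochner formula gives
$\sigma^2\fint_{B_\sigma(x)}|\nabla^2u|^2\lesssim1$ for
$x\in B_{s/4}(x_0)$ and $\sigma\le3s/2$. Hence \eqref{mv2} and Fubini's
theorem give, for $\sigma\le\tau$,
\[
\sup_{B_{s/4}(x_0)}J_\sigma\lesssim\mathfrak M\,\Xi(\sigma),\qquad
\fint_{B_{s/4}(x_0)}J_\sigma\lesssim
\varepsilon\,\frac\sigma s\,\mathfrak M\,\Xi(\tau).
\]
Since $s\le r/\theta^2$, the quadratic mean of $J_\sigma$ over $B_r(x_0)$
is at most
$C(\theta)\varepsilon^{1/2}(\sigma/\tau)^{3/8}\mathfrak M\,\Xi(r)$. This is
integrable against $d\sigma/\sigma$.

For the third term, the Poincar\'e inequality summed over dyadic radii
gives
\[
|G-\Id|(x)\lesssim\varepsilon
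+\int_{B_s(x)}|\nabla^2u|(z)\,d(x,z)^{1-n}dz .
\]
A dyadic decomposition about $z$ shows that
$\int_{B_r(x_0)}d(x,z)^{1-n}|\Phi|^2(x)\,dx\lesssim
r\,\mathfrak M^2\Xi(r)^2$. Therefore
$\fint_{B_r(x_0)}|G-\Id||\Phi|^2\le
C(\theta)\varepsilon\,\mathfrak M^2\Xi(r)^2$.

Putting these bounds into \eqref{three} and taking the supremum over $x_0$
and $r$, we get
$\mathfrak M\le C+(C\theta^{1/4}+C(\theta)\varepsilon^{1/2})\mathfrak M$.
Choose $\theta$ and then $\varepsilon$ so that the bracket is at most
$\frac12$.
\end{proof}

From now on $\theta$ and $R$ are as in lemma \ref{leM}. We put
$\gamma=1/(8n+16)$ and fix $a\in[q,2)$ with
\begin{equation}\label{choice}
a\ge\tfrac74,\qquad(1+\gamma)\tfrac a2-\tfrac\gamma4\ge1 .
\end{equation}

For the next lemma, assume the setting of section 3, and let $u$ be as in
lemma \ref{leT} with $T=1$. Let $\chi$ be a cutoff for $B_1(y)$, and put
\[
\tau=h^{1+\gamma},\qquad t=\tau^2,\qquad v_I=\chi H_t(y,\cdot)\,e_I .
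\]
Inner products are extended complex bilinearly. Define
\[
F(z)=\sum_I\int\langle(-\Delta-z)^{-1}v_I,v_I\rangle,\qquad
F_0(z)=\binom np\int_{\mathbb R^n}
\frac{e^{-2t|\xi|^2}}{|\xi|^2-z}\,\frac{d\xi}{(2\pi)^n}.
\]

\begin{lemma}\label{leF}
Let $z=\zeta^2$, where $|\zeta|=\mu$, $\operatorname{Re}\zeta\ge0$ and
$\eta=\operatorname{Im}\zeta\ge1$. Then
\[
|F(z)-F_0(z)|\lesssim\mathcal E:=\mu^{n-2}\eta^{-\frac32}.
\]
\end{lemma}

\begin{proof}
Put $\Lambda=h/\tau$. Then $\Lambda^{2n+4}h^a\le h^{3/2}\le\eta^{-3/2}$.
Gaussians of width $\tau$ are $O(h^k)$ at distances at least $h$, for every
$k$, and such tails will be dropped without comment.

Let $k_t$ be the Euclidean heat kernel and
$W=(-\Delta_{\mathbb R^n}-z)^{-1}k_t$. Both are regarded as functions of
the radius $s$. Put
\[
E_h=\Lambda^{n+2}\mu^{n-2},\qquad
E_r=\mu^{n-2}(\mu r)^{-\frac{n-1}2}e^{-\eta r/2}\quad(r=2^kh,\ k\ge1).
\]
The standard Hankel function bounds for the Euclidean resolvent kernel,
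convolved with $k_t$, give
\[
|W|+h|W'|+h^2\big(|W''|+|W'|/s\big)\lesssim E_r
\]
for $r/2<s\le r$, and for all $s\le h$ when $r=h$. For every $r\le1$ in our
list, $E_r^2r^{n+a}\le C\mu^{n-3}r^{5/2}e^{-\eta r}$. Hence
\begin{equation}\label{sums}
\sum_r\frac\mu r\,E_r^2\,r^{n+a}
+\frac1{\mu\eta}\sum_r\frac{\mu^2}{r^2}\,E_r^2\,r^{n+a}\lesssim\mathcal E .
\end{equation}

By lemma \ref{leb}, $A_r\subset B_{Cr}(y)$. Fix a constant $r_1\le r_0/2$
with $\{b\le2r_1\}\subset B_{1/2}(y)$. Let $\chi_0$ be supported in
$[0,r_1]$ and equal to $1$ on $[0,r_1/2]$. With $V$ from lemma \ref{leV},
set
\begin{gather*}
f_0=\chi_0(b)W(b),\qquad f=Vf_0,\qquad\varphi=\chi H_t-\chi_0(b)k_t(b),\\
Q_0=\chi H_t+(\Delta+z)f_0,\qquad Q=\chi H_t+(\Delta+z)f .
\end{gather*}
The functions $f_0$ and $f$ are Lipschitz and have bounded Laplacian, also
at $y$. On $A_r$ we have $|f|+h|\nabla f|\lesssim E_r$.

We first estimate $\varphi$. By \cite{CY}, $H_t$ dominates the hyperbolic
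heat kernel composed with $d_y$. By Duhamel's formula, that kernel differs
from $k_t$ by $O(t)$ in $L^1(\HH)$. Thus
\[
\|H_t-k_t(d_y)\|_1\le1-\int_Mk_t(d_y)+Ct\lesssim\tau^a .
\]
Since $|k_t'|\lesssim\Lambda^{n+1}\mu^2|Y'|$, lemma \ref{leb}(3) now gives
$\|\varphi\|_1\lesssim\Lambda^{n+1}h^a$. Also
$\|\varphi\|_\infty\lesssim\Lambda^n\mu^n$. Therefore
\begin{equation}\label{phi}
E_h\|\varphi\|_1+(\mu\eta)^{-1}\|\varphi\|_2^2\lesssim\mathcal E .
\end{equation}
Next, \eqref{radial} and $m(s)-(n-1)/s=O(s)$ show that
$|Q_0-\varphi|\lesssim\frac\mu rE_r(r^2+\mu rw)$ on $A_r$. The derivatives
of $\chi_0$ occur only for $r\asymp1$ and are included in this bound.
Moreover,
\[
Q-\varphi=V(Q_0-\varphi)+(1-V)\chi_0(b)k_t(b)
+2\langle\nabla f_0,\nabla V\rangle+f_0\Delta V .
\]
Lemmas \ref{leb} and \ref{leV} now yield
\begin{equation}\label{res}
\begin{gathered}
\int_{A_r}|Q_0-\varphi|\lesssim\frac\mu rE_r\,r^{n+a},\qquad
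\int_{A_r}|Q-\varphi|^2\lesssim\frac{\mu^2}{r^2}E_r^2\,r^{n+a},\\
\int_{A_r}|f-f_0|^2\lesssim E_r^2\,r^{n+a}.
\end{gathered}
\end{equation}

We use $fe_I$ as an approximation of $(-\Delta-z)^{-1}v_I$. By
\eqref{product}, its residual is
\[
\varrho_I=v_I+(\Delta+z)(fe_I)
=Qe_I+2\nabla_{\nabla f}e_I+\nabla f\cdot\D e_I-\D(f\D e_I).
\]
We have $(-\Delta-z)^{-1}v_I=fe_I+(-\Delta-z)^{-1}\varrho_I$. Use this
twice, together with the symmetry of the resolvent, and integrate by parts
in $\int\langle\varrho_I,fe_I\rangle$. This gives
\begin{align}\label{five}
F(z)={}&\int|e|^2f\chi H_t+\int|e|^2fQ-\int\langle Z,\nabla f^2\rangle\\
&-\sum_I\int f^2|\D e_I|^2
+\sum_I\int\langle(-\Delta-z)^{-1}\varrho_I,\varrho_I\rangle .\notag
\end{align}
We treat the five terms in reverse order, using \eqref{sums} each time.

For $\xi\ge0$ we have $|\xi-z|\ge\mu\eta$, and so
$(\xi+\mu^2)/|\xi-z|\le3\mu/\eta$. Hence the last term is bounded by
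\[
\frac{3\mu}\eta\sum_I\|(\mu^2-\Delta)^{-\frac12}\varrho_I\|_2^2
\lesssim\frac1{\mu\eta}\int\Big(|Q|^2
+(|\nabla f|^2+\mu^2|f|^2)|\nabla^2u|^2\Big).
\]
This is $O(\mathcal E)$ by \eqref{reg1}, \eqref{phi} and \eqref{res}.

By lemma \ref{leZ} and an integration by parts, the third and fourth terms
are bounded by
\[
C\int\Big(|f|^2\big(|\Delta\tr G|+|\nabla^2u|^2\big)
+|f||\nabla f|\,|G-\Id|\,|\nabla^2u|\Big).
\]
This is $O(\mathcal E)$ by \eqref{reg1}.

In the second term we may replace $|e|^2$ by $\binom np$ at the cost of
$O(\mathcal E)$. This follows from \eqref{reg1}, \eqref{phi}, \eqref{res}
and the Cauchy--Schwarz inequality on each $A_r$. Green's identity gives
\[
\int fQ=\int fQ_0+\int(f-f_0)Q-\int(f-f_0)\chi H_t .
\]
The first two integrals on the right are $O(\mathcal E)$ by \eqref{phi} and
\eqref{res}. The third is a Gaussian tail, because $f=f_0$ on $B_h(y)$.

Finally, by lemma \ref{leZ}, \eqref{reg1} and \eqref{phi}, the first term
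equals $\binom np\int_M(Wk_t)(b)+O(\mathcal E)$. Since
$|(Wk_t)'|\lesssim\Lambda^{2n+3}\mu^n|Y'|$, lemma \ref{leb}(3) allows us to
replace this integral by $\int_{\HH}Wk_t$. The latter differs from
$\int_{\mathbb R^n}Wk_t$ by $O(E_ht)$. So the first term of \eqref{five} is
$F_0(z)+O(\mathcal E)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thB}]
Take $T$ from lemma \ref{leT} and replace it by $\min\{T,\theta^2R\}$. By
(B) we still have $\int T^{-a}\lesssim1$. We prove slightly more than is
stated, namely
\begin{equation}\label{more}
\text{\eqref{point} holds whenever }\theta^2R(y)\ge h .
\end{equation}
For such $y$ we have $\ell\asymp h$ on $B_{5T}(y)$, where $T=T(y)$. Apply
\eqref{mv} and \eqref{mv2} with $x=x_0=y$ and $s=T$. By lemma \ref{leM} and
\eqref{reg1}, for $\tau\le\min\{h,T\}$,
\begin{equation}\label{near}
|\ba(y,\tau)|\lesssim\mu^{\frac n2}\Big(\frac h\tau\Big)^{\frac14},\qquad
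\big|\rho_\lambda(y)^{\frac12}-|\ba(y,\tau)|\big|\lesssim
\mu^{\frac n2}\Big(\frac h\tau\Big)^{\frac14}
\Big(\frac\tau T\Big)^{\frac a2}.
\end{equation}
Here we used that the $e_I(y)$ are orthonormal. If $T\lesssim h$, take
$\tau=\min\{h,T\}$. Then
$\rho_\lambda(y)+\mu^n\lesssim\mu^n(h/T)^{1/2}\lesssim\mu^{n-1}/T$, and
\eqref{point} follows.

Otherwise rescale so that $T=1$. The inequality \eqref{point} is invariant
under this change. Now $\mu$ is large, and the hypotheses of section 3 hold
by \eqref{reg2}. Take $\tau=h^{1+\gamma}$. By \eqref{choice} and
\eqref{near}, it suffices to prove
\begin{equation}\label{goal}
|\ba(y,\tau)|^2=c_{n,p}\,\mu^n+O(\mu^{n-1}).
\end{equation}

We use Pleijel's contour argument \cite{Pl}. The functions $F$ and $F_0$
have the form $\int(\xi-z)^{-1}d\mathfrak n(\xi)$ and
$\int(\xi-z)^{-1}d\mathfrak n_0(\xi)$, for finite positive measures on
$[0,\infty)$. The integrals of $e^{2t\xi}1_{[0,\lambda]}(\xi)$ against
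these measures are $|\ba(y,\tau)|^2$ and $c_{n,p}\mu^n$, respectively. Let
$z_0$ be the point of the circle $|z|=\lambda$ with $\eta=1$. Then
$|z_0-\lambda|\asymp\operatorname{Im}z_0\asymp\mu$. The points $z_0$ and
$\bar z_0$ divide the circle into a short arc $\mathcal C'$ through
$\lambda$ and a long arc $\mathcal C$. Put
$c_1=\frac1{2\pi i}\int_{\mathcal C'}e^{2tz}dz=O(\mu)$. For $\xi\ge0$,
\[
\Big|e^{2t\xi}1_{[0,\lambda]}(\xi)
-\frac1{2\pi i}\int_{\mathcal C}\frac{e^{2tz}\,dz}{z-\xi}
-\frac{c_1}{z_0-\xi}\Big|\lesssim\frac{\mu^2}{|\xi-z_0|^2}.
\]
For $|\xi-\lambda|\ge C\mu$ this follows from Cauchy's formula, by freezing
$(z-\xi)^{-1}$ at $z_0$ on $\mathcal C'$. For the remaining $\xi$ each term
on the left is bounded. To see this for the integral, note that
$|e^{2tz}-e^{2t\xi}|\lesssim t|z-\xi|$ and $|z_0-\xi|=|\bar z_0-\xi|$.

Integrating against $\mathfrak n$ and $\mathfrak n_0$, we obtain
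\[
\big||\ba(y,\tau)|^2-c_{n,p}\mu^n\big|\lesssim
\int_{\mathcal C}|F-F_0|\,|dz|+\mu|F-F_0|(z_0)
+\mu\operatorname{Im}F_0(z_0).
\]
By lemma \ref{leF} and conjugation, the integral is at most
\[
C\mu^n\int_{1/\mu}^{\pi/2}(\mu\vartheta)^{-\frac32}d\vartheta
\lesssim\mu^{n-1},
\]
and the second term is $O(\mu^{n-1})$ as well. Splitting the integral that
defines $F_0$ at $|\xi|=2\mu$, we find
$\operatorname{Im}F_0(z_0)\lesssim\mu^{n-2}+\mu^{-3}\tau^{-n}
\lesssim\mu^{n-2}$. This proves \eqref{goal}.
\end{proof}

\section{Counting the eigenvalues}

It remains to bound the mass of $\rho_\lambda$ on the small set that is not
covered by \eqref{more}. This is the only place where topology enters. The
next lemma is a version for forms of Semmes's derivation of Poincar\'e
inequalities from local contractibility \cite{Se}. In it, constants may
depend on $L$.

\begin{lemma}\label{leS}
Assume the hypothesis of theorem \ref{thC}(4). There is a constant $r_2>0$
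with the following property. For each $r\le r_2$ there is an integral
operator $S_r$ on $p$-forms, with kernel bounded by $Cr^{-n}$, such that
\[
\|\omega\|_2^2\le\Big|\int\langle S_r\omega,\omega\rangle\Big|
+Cr\|\omega\|_2\|\D\omega\|_2\qquad\text{for all smooth }\omega .
\]
\end{lemma}

\begin{proof}
We shall construct a closed $n$-form $\Theta$ on
$M\times M\times(0,r_2]$ with three properties. It is supported in
$\{(x,y,r):d(x,y)\le Cr\}$, it satisfies $|\Theta|\lesssim r^{-n}$, and it
has integral $1$ over each $\{x\}\times M\times\{r\}$.

Granting this, put $\Upsilon=\omega(x)\wedge*\omega(y)$. The integral of
$\Theta\wedge\Upsilon$ over $M\times M\times\{r\}$ has the form
$\int\langle S_r\omega,\omega\rangle$, with $S_r$ as required. By Stokes'
theorem and Schur's test, it differs from the integral over
$M\times M\times\{s\}$, $s<r$, by at most
$Cr\|\omega\|_2\|\D\omega\|_2$. The latter integral tends to
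$\pm\|\omega\|_2^2$ as $s\to0$. Indeed, by the homotopy formula in a
tubular neighborhood of the diagonal, $\Upsilon$ is the sum of
$(\omega\wedge*\omega)(x)$, an exact form, and a form vanishing along the
diagonal. This proves the lemma.

To construct $\Theta$, choose a maximal $r$-separated subset of $M$ for
each $r=2^{-k}r_2$. List all the resulting pairs as $(x_i,r_i)$. Put
$I_i=(r_i/2,2r_i)\cap(0,r_2]$. Let $\psi_i$ be a partition of unity on
$M\times(0,r_2]$, subordinate to the sets $B_{2r_i}(x_i)\times I_i$, with
$|d\psi_i|\lesssim1/r_i$. For a tuple $\sigma=(i_0,\dots,i_k)$ and an
alternating cochain $c$, write
\[
\psi_\sigma=\psi_{i_0}d\psi_{i_1}\wedge\dots\wedge d\psi_{i_k},\qquad
\mathcal Wc=\sum_\sigma c(\sigma)\psi_\sigma .
\]
This is Whitney's map. It satisfies $d\mathcal W=\mathcal W\partial^*$,
where $\partial^*$ is the coboundary.

Let $\sigma$ be a simplex of the nerve of the cover. Let
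$(x_\sigma,r_\sigma)$ be one of its vertices and
$I_\sigma=\bigcap_{i\in\sigma}I_i$. For $\Lambda\ge2$ define a complex
$P_\sigma(\Lambda)$ as follows. Its vertices are the $i$ with
$I_i\cap I_\sigma\ne\emptyset$. Its simplices are the sets of vertices in
which $d(x_i,x_j)\le\Lambda(r_i+r_j)$ for all pairs. A cochain $c$ on
$P_\sigma(\Lambda)$ defines a form $\mathcal Wc$ on $M\times I_\sigma$.
Call $c$ \emph{controlled} if $|c|\le C$, and $c$ vanishes on all simplices
having a vertex farther than $Cr_\sigma$ from $x_\sigma$. Only boundedly
many simplices lie within that distance.

For $s\in I_\sigma$, the functions $\psi_i(\cdot,s)$ define a map
$\mathsf f:M\to P_\sigma(2)$, and $\mathcal Wc$ represents
$\mathsf f^*[c]$ when $c$ is a cocycle. If $r_2$ is small in terms of
$\Lambda$, local contractibility extends $i\mapsto x_i$, skeleton by
skeleton, to a continuous map $\mathsf g:P_\sigma(\Lambda)\to M$. The image
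of each simplex has diameter at most $C(\Lambda)r_\sigma$. For the same
reason $\mathsf g\mathsf f$ is homotopic to the identity. Also
$\mathsf f\mathsf g$ is linearly homotopic to the inclusion inside
$P_\sigma(\Lambda')$, for some $\Lambda'=\Lambda'(\Lambda)$. We draw two
conclusions.

\smallskip
(i) \emph{There is a controlled $n$-cocycle $c$ on $P_\sigma(\Lambda)$ with
$\int_M\mathcal Wc=1$.} Pull back by $\mathsf g$ the generator of
$H^n(M,M\setminus\{x_\sigma\})$. This gives a cocycle with the required
support and integral. The cocycles with such support form the kernel of a
matrix of bounded size with entries $0,\pm1$. They are therefore spanned by
bounded integer cocycles. One of these has a nonzero integral, which is an
integer, and we divide by it.

\smallskip
(ii) \emph{Let $c$ be a controlled $j$-cocycle on $P_\sigma(\Lambda')$,
$1\le j\le n$, with $\int_M\mathcal Wc=0$ if $j=n$. Then on
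$P_\sigma(\Lambda)$ it is the coboundary of a controlled cochain.} The form
$\mathcal Wc$ on $M\times\{s\}$ is supported in a ball $B$ of radius
$Cr_\sigma$, which is contractible in a ball $B'$ of radius $LCr_\sigma$.
The map $H_c^j(B)\to H_c^j(B')$ is Poincar\'e dual to
$H_{n-j}(B)\to H_{n-j}(B')$. Hence $\mathcal Wc$ has a primitive with
compact support in $B'$. Pull back by $\mathsf g$ and use the linear
homotopy. It follows that $c$ is exact on $P_\sigma(\Lambda)$ relative to
the subcomplex spanned by the vertices farther than $C'r_\sigma$ from
$x_\sigma$. Finding a primitive is then a solvable linear system of bounded
size with coefficients $0,\pm1$, so there is a bounded solution.

\smallskip
Put $\Lambda_n=2$ and $\Lambda_{k-1}=\Lambda'(\Lambda_k)$. For each vertex
$i$ of the nerve choose $c_i$ on $P_i(\Lambda_0)$ by (i). Note that
$P_\sigma(\Lambda)$ is contained in the corresponding complex of each face
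$\partial_l\sigma$. By (ii) and induction on $k=\dim\sigma\le n$, there are
controlled $(n-k)$-cochains $c_\sigma$ on $P_\sigma(\Lambda_k)$,
alternating in $\sigma$, with
\[
\partial^*c_\sigma=\sum_l(-1)^lc_{\partial_l\sigma}.
\]
For $k=n+1$, the image of the right side under $\mathcal W$ is a locally
constant function on $M\times I_\sigma$ with small support. So it is zero.
Set
\[
\Theta_k=\sum_{\dim\sigma=k}\psi_\sigma(x,r)\wedge(\mathcal Wc_\sigma)(y,r),
\]
and let $\Theta_k'$ be the same sum with
$\sum_l(-1)^lc_{\partial_l\sigma}$ in place of $c_\sigma$. Then
$d\Theta_k=\Theta'_{k+1}+(-1)^k\Theta'_k$, with
$\Theta'_0=\Theta'_{n+1}=0$. Thus
$\Theta=\Theta_0\pm\Theta_1\pm\dots\pm\Theta_n$ is closed for a suitable
choice of signs, and it has the three required properties.
\end{proof}

\begin{proof}[Proof of theorem \ref{thC}]
(1) Integrate \eqref{point} over $\{T\ge h\}$. The complement of this set
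has volume at most $h\int T^{-1}\lesssim h$.

Next we observe that \eqref{weyl} follows from the bound
\begin{equation}\label{crude}
\sup_{x\in M}\int_{B_h(x)}\rho_\lambda\lesssim1 .
\end{equation}
Indeed, $R$ is $1$-Lipschitz, so by (B) the set $\{\theta^2R<h\}$ is
covered by $O(h^{1-n})$ balls of radius $h$. It therefore contributes
$O(\mu^{n-1})$ to the integral in \eqref{weyl}. On its complement we use
\eqref{more} and $\int T^{-1}\lesssim1$.

(2) For $p=0,1$, the Bochner formula and semigroup domination \cite{HSU}
bound the heat kernel on $p$-forms by $e^{(n-1)t}H_t$. Taking $t=1/\lambda$
gives $\rho_\lambda\lesssim\mu^n$, and hence \eqref{crude}. The Hodge star
gives the cases $p=n,n-1$.

(3) The Hodge decomposition and the Hodge star give
$N_2-b_2=2(N_1-b_1-N_0+1)$. Now use (2), noting that
$b_1\le N_1(1)\lesssim1$.

(4) Let $\chi$ be a cutoff for $B=B_{2h}(x)$. Lemma \ref{leS} gives
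\[
\|\chi\phi_j\|_2\le\|1_BS_r(\chi\phi_j)\|_2+Cr\|\D(\chi\phi_j)\|_2 .
\]
The operator $1_BS_r\chi$ has Hilbert--Schmidt norm $O((h/r)^n)$. Square,
sum over $\lambda_j\le\lambda$, and use \eqref{cacc}. This yields
\[
\int_{B_h(x)}\rho_\lambda\lesssim\Big(\frac hr\Big)^{2n}
+\Big(\frac rh\Big)^2\int_{B_{2h}(x)}\rho_\lambda .
\]
Take the supremum over $x$, and let $r$ be a small fixed multiple of $h$.
The last term is absorbed, and \eqref{crude} follows.
\end{proof}

\begin{proof}[Proof of theorem \ref{thA}]
By Grove and Petersen \cite{GP}, there is $L=L(n,K,D,v)$ such that every
ball of radius $r\le1/L$ in $M$ is contractible in the concentric ball of
radius $Lr$. Apply theorem \ref{thC}(4).
\end{proof}

\begin{proof}[Proof of corollary \ref{cor}]
(1) By \eqref{weyl}, both $N_p(\lambda_k)$ and its left limit are equal to
\[
c_{n,p}\vol(M)\lambda_k^{\frac n2}+O\big((1+\lambda_k)^{\frac{n-1}2}\big).
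\]
The number $k$ lies between them, and their difference is the multiplicity.
Both claims follow.

(2) By \eqref{point}, in every degree the sum of $|\phi_j|^2(y)$ over the
given window is $O(\lambda^{(n-1)/2}/T(y))$. The forms $d\omega$ and
$\delta\omega$ are combinations of eigenforms in the same window, and their
$L^2$ norms are at most $\sqrt\lambda+1$. Now apply the Cauchy--Schwarz
inequality.
\end{proof}

We close with two limitations. Unlike those of \cite{WZ}, our constants are
not explicit, because (A) and (B) rest on compactness arguments. Also, we
do not know whether the factor $T(y)^{-1}$ in corollary \ref{cor} can be
removed for functions under a lower sectional curvature bound.

\end{document}
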